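\documentclass[12pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{fact}[equation]{Fact}

\newcommand{\Z}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\hG}{\widehat G}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\val}{val}
\newcommand{\Eq}{\mathsf{Eq}}
\newcommand{\Str}{\mathsf{Str}}
\newcommand{\Run}{\mathsf{Run}}
\newcommand{\Acc}{\mathsf{Acc}}
\newcommand{\Null}{\mathsf{Null}}

\title[Cones, polygons, recursion]{The subgroups of groups with simply connected asymptotic cones}
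\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finitely generated group embeds in a group all of whose asymptotic cones are simply connected if and only if its word problem can be solved by nondeterministic divide and conquer. The same construction determines the exponent in the embedding theorem of Birget, Olshanskii, Rips, and Sapir. From 2 upwards, the infimal exponent of the Dehn function of a finitely presented overgroup equals the exponent of the word problem on a nondeterministic Turing machine with one tape. All of our embeddings are undistorted.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Following Kent \cite{Kent}, call a finitely generated group a \emph{prairie group} if all of its asymptotic cones are simply connected. By a criterion of Gromov, this means that every long loop in the Cayley graph can be cut into a bounded number of loops of half its length. Prairie groups are finitely presented, with polynomially bounded Dehn function and linear filling length \cite{Gro,Pap,Ril}. A polynomial Dehn function is not enough to make a group a prairie group \cite{Bri,SBR,OS06}. The standard examples are:
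\begin{itemize}
\item Virtually nilpotent groups \cite{Pansu}.
\item Groups with at most quadratic Dehn function \cite{Pap}.
\item Strongly shortcut groups \cite{Hoda}.
\item Direct products of prairie groups, and groups hyperbolic relative to prairie groups \cite{DS}.
\end{itemize}
Cashen, Hoda, and Woodhouse \cite{CHW} drew attention to the shortage of examples and added an infinite family of snowflake groups. In this paper we determine the whole class, up to passing to subgroups.

The model for such a result is the theorem of Birget, Olshanskii, Rips, and Sapir \cite{BORS}: a finitely generated group embeds in a finitely presented group with polynomial Dehn function if and only if its word problem is in NP. For prairie groups the relevant algorithms are the following. A \emph{divide and conquer procedure}, on an input of length $n$, computes nondeterministically for $O(n)$ steps and then calls itself on at most $N$ strings of length at most $\lambda n$. Here $N$ and $\lambda<1$ are constants, and the input is accepted if all of the calls are. The strings need not be words in the generators of the group; see Definition~\ref{def:dc}.

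Our first main result is:
\begin{theorem*}[Theorem~\ref{thm:A}]
A finitely generated group $G$ embeds in a prairie group if and only if its word problem can be solved by divide and conquer. In that case there is an undistorted embedding.
\end{theorem*}

For instance, all finitely generated contracting self-similar groups and all free solvable groups of finite rank are undistorted subgroups of prairie groups (Corollary~\ref{cor:examples}). Under standard kinds of hypotheses from complexity theory, the class in the theorem does not contain every group with word problem in NP, and no single polynomial bounds the Dehn functions needed to embed its members (Corollary~\ref{cor:position}).

The construction also controls Dehn functions. If the word problem of $G$ is in nondeterministic time $n^a$ on a multitape machine, then \cite{BORS} gives an overgroup with Dehn function $\preceq n^{8a+2}$. The best published bound we know is Wagner's $n^4+n^{2a+\epsilon}$ \cite{Wag25}; that paper also announces a further refinement. Wagner has also embedded free Burnside groups of large exponent in groups with quadratic Dehn function \cite{Wag20}. In the other direction, a Dehn function $n^\alpha$ gives a multitape algorithm running in time $n^\alpha$. Thus a factor of at least two separates the exponents in the two directions. Our second main result closes this gap by changing the machine model.

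\begin{theorem*}[Theorem~\ref{thm:B}]
For a finitely generated group $G$ and a real number $\alpha\geq2$, the following are equivalent.
\begin{enumerate}
\item For every $\epsilon>0$, the group $G$ embeds in a finitely presented group with Dehn function $\preceq n^{\alpha+\epsilon}$.
\item For every $\epsilon>0$, the word problem of $G$ is accepted in time $O(n^{\alpha+\epsilon})$ by a nondeterministic Turing machine with one tape.
\end{enumerate}
When these hold, the embeddings can be chosen undistorted.
\end{theorem*}

\subsubsection*{The idea of the construction}
Subdividing a loop is itself a divide and conquer procedure, so the substance of the first theorem is the converse.

We first embed $G$ in an infinitely presented small cancellation group $\hG$ that contains a code word for each assertion about the procedure. A code word is trivial exactly when its assertion is true. Up to finitely many relations, the relations of $\hG$ follow from finitely many \emph{schemes}. A scheme is a word in some constants and some variables that range over a free group, so each instance is a polygon with a bounded number of sides.

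Next we embed the group $H$ of a universal polygon in a $\CAT(0)$ group $K$. Attaching one copy of $K$ to $K\times\hG$ for each scheme fills all of the polygons. One level of the recursion then becomes one subdivision of a loop.

\subsubsection*{Where is the difficulty?}
Every loop of the overgroup has to be subdivided, including those created by the construction. The troublesome ones bound long stacks of parallel corridors. Such a stack can be subdivided if there are short paths across it, and these need not exist. Olshanskii and Sapir \cite{OS06} showed that a very simple $S$--machine already gives a group whose cones are not simply connected.

We get the short paths from an isolation property. The subgroup $H$ is undistorted in $K$, and two of its cosets can stay close only along a single side of a polygon. Sides are convex, so the corridors of a stack fellow travel. Constructing $K$ with this property is the main geometric step.

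Several ingredients come from earlier work. Amalgamating along the graph of a homomorphism is a form of Higman's rope trick \cite{Hig}. The group $K$ is built with Davis's reflection trick \cite{Davis}, and its design was suggested by the hubs and locked sectors of $S$--machines \cite{SBR,BORS}. Our clauses are in the style of Smullyan's elementary formal systems \cite{Smu}. Organizing a filling by escapes, traces, and enfilades is adapted from \cite{CHW}. Planar separators were used to simulate two stacks on one tape by Li \cite{Li}.

\subsubsection*{Outline of the paper}
Section~\ref{sec:prelim} fixes definitions. In Section~\ref{sec:polygon} we construct $H\leq K$, and in Section~\ref{sec:schemes} we construct $\hG$. These two sections are independent. Section~\ref{sec:fill} combines them and bounds fillings at every scale. Section~\ref{sec:tape} concerns machines with one tape and is needed only for the second theorem. The main theorems are deduced in Section~\ref{sec:closing}.

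\section{Preliminaries}\label{sec:prelim}
\subsection{Basics}
Groups carry word metrics from finite generating sets. A word is \emph{null} if it represents the identity. A subgroup is \emph{undistorted} if its inclusion is a quasi-isometric embedding. We write $f\preceq g$ if $f(n)\leq Cg(Cn)+Cn+C$ for some $C$. We write $a\lesssim b$ or $a=O(b)$ if $a\leq Cb$, where $C$ depends only on the groups, generating sets, and machines under discussion.

Two maps $\sigma,\sigma'$ from $[0,1]$ to a metric space are \emph{$\delta$--close} if $d(\sigma(\tau),\sigma'(\tau))\leq\delta$ for all $\tau$. A family of such maps has the \emph{fellow traveller property} if, for every $\delta\geq1$, any two members whose corresponding endpoints are within $\delta$ are $O(\delta)$--close. Linearly parameterized geodesics in a $\CAT(0)$ space have this property.

For an element $u$ of a free group and $\tau\in[0,1]$, let $u(\tau)$ be the prefix of length $\lfloor\tau|u|\rfloor$ of the reduced word for $u$. We apply this notation to tuples componentwise.

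\subsection{Fillings and asymptotic cones}
For a null word $w$ and $\mu>0$, let $\Area_\mu(w)$ be the least $j$ such that $w$ is freely equal to a product of $j$ conjugates of null words of length at most $\mu$. Equivalently, it is the least number of regions in a van Kampen diagram for $w$ of mesh at most $\mu$. The only fact about asymptotic cones that we need is the criterion of Gromov and Papasoglu.

\begin{thm}[{\cite{Pap}, \cite[Theorem~II.4.3.1]{BRS}}]\label{thm:lsp}
A finitely generated group is a prairie group if and only if for every $\lambda\in(0,1)$ there are $N$ and $J$ such that $\Area_{\lambda|w|+J}(w)\leq N$ for every null word $w$.
\end{thm}

Say that $w$ is \emph{assembled} from null words $\rho_1,\dots,\rho_j$ if it is obtained from the empty word by inserting these words one after another, at arbitrary positions, and performing free reductions at any time. The next lemma groups many small relations into a few regions.

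\begin{lemma}\label{lem:assemble}
If $w$ is assembled from null words $\rho_i$ of total length $\ell$, and $r\geq1$, then
\[\Area_{4r}(w)\leq 1+3\ell/r+\sum_{|\rho_i|>r}\Area_{4r}(\rho_i).\]
\end{lemma}
\begin{proof}
The free reductions can be postponed to the end, so assume there are none. Each $\rho_i$ then determines a null subword of $w$, its \emph{span}, running from its first letter to its last. Any two spans are nested or disjoint. Regard $w$ itself as the span of an empty word.

If $|w|\leq r$, one region suffices. Otherwise let $w'$ be an innermost span of length greater than $r$, say that of $\rho$. It consists of the letters of $\rho$ and of spans of length at most $r$. Without cutting those spans, cut $w'$ into at most $1+|w'|/r$ subwords of length at most $2r$. Erasing the spans from one subword costs one region of perimeter at most $4r$. What remains is $\rho$, which costs one region if $|\rho|\leq r$. So we can erase $w'$ at a cost of $3|w'|/r$, plus $\Area_{4r}(\rho)$ if $|\rho|>r$. Conclude by induction.
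\end{proof}

\subsection{Divide and conquer}
\begin{definition}\label{def:dc}
Let $N\geq1$ and $0<\lambda<1$. A \emph{divide and conquer procedure} with parameters $(N,\lambda)$ over a finite alphabet $\Omega$ is a nondeterministic multitape Turing machine with the following property. Every run on an input $x\in\Omega^*$ takes $O(|x|+1)$ steps, and either fails or outputs a list of at most $N$ strings in $\Omega^*$, each of length at most $\lambda|x|$. These strings are the \emph{calls} of the run, and the list may be empty.

The \emph{language} of the procedure is the smallest $\Lambda\subseteq\Omega^*$ that contains every input having a successful run all of whose calls lie in $\Lambda$.

The word problem of $G=\langle X\rangle$ can be \emph{solved by divide and conquer} if there is such a procedure, with $X^{\pm1}\subseteq\Omega$, for which a word over $X^{\pm1}$ lies in $\Lambda$ exactly when it is null.
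\end{definition}

Carrying out $j$ levels of the recursion within one run gives a procedure with the same language and with parameters $(N^j,\lambda^j)$. We call this \emph{unrolling}. It follows that a procedure may also make a bounded number of calls of length $O(|x|)$ to a previously constructed procedure: give the latter a disjoint alphabet, and unroll it until its calls are short enough. Inputs of bounded length are decided from a table. In particular, the property in Definition~\ref{def:dc} is independent of $X$ and passes to finitely generated subgroups.

A language $L$ \emph{reduces in time $S$} to $\Lambda$ if there is a nondeterministic multitape machine such that every $w\in L$ has a run of $O(S(|w|))$ steps with output in $\Lambda$, while no $w\notin L$ has a run with output in $\Lambda$.

We will repeatedly use the following consequence of summing a geometric series.
\begin{fact}\label{fact:rec}
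Let $b\geq1$ and $b\lambda^\beta<1$. Suppose that $a(\ell)\leq1$ for $\ell\leq\ell_0$, and that $a(\ell)\leq b\,a(\lambda\ell)+C(\ell/\ell_0)^\beta$ for $\ell>\ell_0$. Then $a(\ell)\leq C'(1+(\ell/\ell_0)^\beta)$, where $C'$ does not depend on $\ell_0$.
\end{fact}

\section{Polygon groups}\label{sec:polygon}
Let $F$ be a nontrivial finitely generated free group and let $W=F^k$. Take copies $W_1,\dots,W_{2m}$ of $W$, and write $w_i$ for the copy of $w\in W$ in $W_i$. The \emph{polygon group} is
\begin{equation}\label{eq:H}
H:=\langle W_1,\dots,W_{2m}\mid w_1w_2^{-1}w_3w_4^{-1}\cdots w_{2m-1}w_{2m}^{-1}=1\text{ for all }w\in W\rangle.
\end{equation}
It retracts onto each $W_i$. In a group containing $H$, a \emph{side segment} in the coset $gH$ is a map $\tau\mapsto gh\,w(\tau)_i$ on $[0,1]$, where $h\in H$, $w\in W$, and $1\leq i\leq2m$. Constant maps are included.

The goal of this section is:
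\begin{thm}\label{thm:polygon}
For every sufficiently large even $m$, the group $H$ embeds in a $\CAT(0)$ group $K$ so that the following hold.
\begin{enumerate}
\item\label{P:undist} $H$ is undistorted.
\item\label{P:iso} Let $\delta\geq1$. If two points of a coset $gH$ both lie within $\delta$ of one other coset $g'H$, then they lie within $O(\delta)$ of the respective endpoints of a side segment in $gH$.
\item\label{P:ft} The side segments in $K$ have the fellow traveller property.
\end{enumerate}
\end{thm}

We will fill a polygon with $2m$ wedges around its center, each wedge consisting of five right triangles.

\subsection{Gluing in a cycle}
In this section a \emph{complex} is a finite connected piecewise Euclidean complex with a base vertex $o$. Subcomplexes are connected and contain $o$.

\begin{lemma}\label{lem:cycle}
Let $n\geq5$ and let $Z_i$, $i\in\Z/n$, be nonpositively curved complexes. Suppose that $Z_i$ has locally convex subcomplexes $Y_i^-$ and $Y_i^+$ that meet only in $o$, and whose links are at distance at least $\theta$ in the link of $o$. Form $Z$ by identifying each $Y_i^+$ with $Y_{i+1}^-$ by a based cellular isometry. If $n\theta\geq2\pi$, then $Z$ is nonpositively curved, and each $Z_i$ and each $Z_i\cup Z_{i+1}$ is locally convex in $Z$.
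\end{lemma}
\begin{proof}
Away from $o$ at most two of the $Z_i$ meet, and the claims follow from the gluing theorem \cite[II.11.1]{BH}. The link $L$ of $o$ is a cycle of links $L_i$. Let $\tilde L$ be the cover obtained by gluing copies of the $L_i$ in a line. The Euclidean cone on a finite subchain of $\tilde L$ is $\CAT(0)$, again by the gluing theorem, and the cones on its subchains are convex in it. By Berestovskii's theorem \cite[II.3.14]{BH}, finite subchains are therefore $\CAT(1)$, and their subchains are $\pi$--convex.

Crossing an $L_i$ from one gluing locus to the other takes length at least $\theta$. Hence every loop in $L$ of length less than $2\pi$ lifts to a loop in $\tilde L$, so it is not a closed geodesic. Since $L$ is compact and locally $\CAT(1)$, it is $\CAT(1)$ \cite[II.4.16]{BH}. Finally, distinct lifts of $L_i$, or of $L_i\cup L_{i+1}$, are at distance at least $(n-2)\theta>\pi$. So these sets are $\pi$--convex in $L$.
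\end{proof}

\subsection{The wedge}
Let $E$ be the group generated by ten copies of $W$, given by homomorphisms $x,y,p,q,d,a_1,a_2,c_1,c_2,\iota\colon W\to E$, with the following relations. For each of the five triples
\begin{equation}\label{eq:triples}
(e,f,g)=(x,a_1,p),\quad(p,\iota,q),\quad(y,c_1,q),\quad(y,c_2,d),\quad(x,a_2,d),
\end{equation}
the images of $e$ and $f$ commute, and $g(w)=e(w)f(w)$ for all $w\in W$. Thus each triple is a copy of $W\times W$ with its two factors and its diagonal. Put
\[A:=\langle a_1(W),a_2(W)\rangle,\qquad C:=\langle c_1(W),c_2(W)\rangle.\]
The next lemma shows that $\iota$ is injective, and we identify $W$ with $\iota(W)$.

\begin{lemma}\label{lem:wedge}\hfill
\begin{enumerate}
\item\label{W:npc} $E$ is the fundamental group of a nonpositively curved complex $Z_E$. The subgroups $W$, $A$, and $C$ are carried by locally convex subcomplexes, of which the last two meet only in $o$.
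\item\label{W:AC} $W\subseteq AC$.
\item\label{W:free} Let $J\in\{A,C\}$ and $g=g_1\cdots g_n$, where $n\geq1$ and the $g_i$ are nontrivial elements taken alternately from $W$ and $J$, starting with either. Then $|g_1|\lesssim|g|_E$, where $|g_1|$ is measured in $W$ or $J$. In particular $W$ is undistorted and $W*J\to E$ is injective.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Y$ be the product of $k$ roses, with $\pi_1Y=W$. Give $x$ and $y$ the scale 1, give $p$ and $d$ the scale 4, and give $q$ the scale 16. Give the middle term of each triple the scale dictated by Pythagoras' theorem.

For a triple $(e,f,g)$, take the product of two copies of $Y$, rescaled according to $e$ and $f$. Subdivide it so that the diagonal is a subcomplex. The diagonal is a copy of $Y$ with the scale of $g$. It is locally convex, and it meets the first factor only in $o$, at angle at least $\arccos(1/4)>2\pi/5$. Cyclically consecutive triples in \eqref{eq:triples} share $p,q,y,d,x$, respectively, and in each triple the shared terms are the first factor and the diagonal. So Lemma~\ref{lem:cycle} gives a nonpositively curved complex $Z_E$. Its fundamental group is $E$, by van Kampen's theorem.

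The fifth and first pieces together form a locally convex product $Y\times(Y\vee Y)$, whose second factor carries $A\cong W*W$. The third and fourth pieces do the same for $C$, and a factor of the second piece carries $W$. This proves \eqref{W:npc}.

We have $p(w)=d(w)a_2(w)^{-1}a_1(w)$ and $q(w)=d(w)c_2(w)^{-1}c_1(w)$. Hence
\[\iota(w)=p(w)^{-1}q(w)=a_1(w)^{-1}a_2(w)\cdot c_2(w)^{-1}c_1(w),\]
which proves \eqref{W:AC}.

For \eqref{W:free}, kill $y(W)$ if $J=A$, and kill $x(W)$ if $J=C$. The quotients of $E$ are, respectively,
\[(x(W)\times A)*_{p(W)}(p(W)\times\iota(W))\quad\text{and}\quad(y(W)\times C)*_{q(W)}(p(W)\times\iota(W)).\]
Let $R$ be the amalgamated subgroup. Both vertex groups retract onto $R$, so the amalgam retracts onto each vertex group, and these are undistorted. No $g_i$ lies in $R$, so $g_1\cdots g_n$ is reduced. Therefore every path from 1 to $g$ in the generators of the vertex groups meets $g_1R$.

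It remains to bound $d(1,g_1R)$ from below in the vertex group containing $g_1$. That group is a direct product with $g_1$ in its second factor, and $R$ consists of pairs $(w,w')$ with $|w'|\leq|w|$. The element $(w,g_1w')$ has length $|w|+|g_1w'|\geq|g_1|$.
\end{proof}

\subsection{Reflecting the wedge}
Let $m\geq4$ be even, and define
\[K^+:=\langle E,t,z\mid t^2,\ z^2,\ (tz)^m,\ [t,A],\ [z,C]\rangle,\qquad H^+:=\langle W,t,z\rangle\leq K^+.\]
Killing $E$ retracts $K^+$ onto the dihedral group $D=\langle t,z\rangle$ of order $2m$. Let $K$ be the kernel. Enumerate $D$ as $\omega_i=tzt\cdots$ with $i$ letters, for $i\in\Z/2m$.

The group $K$ is obtained from the $2m$ groups $\omega_iE\omega_i^{-1}$ by identifying, in cyclically consecutive ones, alternately the copies of $A$ and the copies of $C$. Indeed, $D$ acts on the group so presented, and the semidirect product has the presentation of $K^+$. Thus $K$ is the fundamental group of $2m$ copies of $Z_E$ glued in a cycle. The links of the subcomplexes for $A$ and $C$ are compact and disjoint, so Lemma~\ref{lem:cycle} applies once $m$ is large. Then $K$ is a $\CAT(0)$ group. Moreover, $W_i:=\omega_iW\omega_i^{-1}$ preserves a convex copy of the rescaled universal cover of $Y$ through the base point. Side segments are therefore uniformly close to linearly parameterized geodesics. This gives Theorem~\ref{thm:polygon}\eqref{P:ft}.

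To study $H^+$ we use a second description of $K^+$. A \emph{mirror} is a coset $eA$ or $eC$ in $E$, and its \emph{type} is $A$ or $C$ accordingly. Let $U$ be the Coxeter group generated by the set $\cM$ of mirrors, in which the product of two distinct mirrors has order $m$ if they intersect and infinite order otherwise. Comparing presentations gives
\[K^+=U\rtimes E,\]
where the mirrors $eA$ and $eC$ correspond to $ete^{-1}$ and $eze^{-1}$.

Let $\cM_0$ be the set of mirrors that meet $W$, and let $U_0=\langle\cM_0\rangle$. Then $H^+=U_0\rtimes W$. By Lemma~\ref{lem:wedge}, each mirror in $\cM_0$ meets $W$ exactly once, and any two of them of different types intersect. Since $U_0$ is a standard parabolic subgroup, it follows that
\[H^+=\langle W,t,z\mid t^2,\ z^2,\ (twzw^{-1})^m\text{ for all }w\in W\rangle.\]
With $w_i=\omega_iw\omega_i^{-1}$, the word $(twzw^{-1})^m$ becomes the relator in \eqref{eq:H}. The generators of $D$ act on indices by $i\mapsto\pm1-i$, which takes this relator to a cyclic permutation of its inverse. Hence $H^+=H\rtimes D$, and $H^+\cap K$ is the polygon group $H$.

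\subsection{Undistortion and isolation}
We use the following standard facts about Coxeter groups; see \cite[Section~2.3]{AB} and \cite[Theorem~2.2.2]{BB}. A \emph{prefix} of $u$ is an element represented by an initial segment of a reduced word for $u$.

\begin{fact}\label{fact:cox}\hfill
\begin{enumerate}
\item Every word for $u\in U$ has a subsequence that is a reduced word for $u$. It also has a subsequence representing any given prefix of $u$. All reduced words for $u$ use the same set of letters, and these lie in $\cM_0$ if $u\in U_0$.
\item\label{C:descent} If two distinct generators are both prefixes of $u$, then they generate a finite group, whose longest element is a prefix of $u$.
\item\label{C:double} A double coset of $U_0$ has a unique shortest element $u_0$. Each of its elements can be written $bu_0b'$, with $b,b'\in U_0$ and with Coxeter lengths adding. The group $U_0\cap u_0U_0u_0^{-1}$ is generated by $\cM_0\cap u_0\cM_0u_0^{-1}$.
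\end{enumerate}
\end{fact}
Because $m$ is even, erasing the letters outside $\cM_0$ defines a retraction $\varrho\colon U\to U_0$. It commutes with conjugation by $W$.

An \emph{itinerary} for $ue\in U\rtimes E$ is a sequence $1=e_0,e_1,\dots,e_n,e_{n+1}=e$ in $E$, together with mirrors $\mu_i\ni e_i$ for $1\leq i\leq n$ such that $u=\mu_1\cdots\mu_n$. Its \emph{cost} is $n+\sum_id_E(e_i,e_{i+1})$. A word in $t$, $z$, and the generators of $E$ determines an itinerary: follow its image in $E$, and record a mirror at each $t$ or $z$. Consequently the word length of $ue$ in $K^+$ is the least cost of an itinerary. Omitting terms does not increase the cost. So, for word length in $K^+$,
\begin{equation}\label{eq:sub}
|u'|\leq|u|\quad\text{if $u'$ is $\varrho(u)$, a prefix of $u$, or a letter of a reduced word for $u$.}
\end{equation}

\begin{lemma}\label{lem:undist}
$H^+$ is undistorted in $K^+$.
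\end{lemma}
\begin{proof}
Take a cheapest itinerary for an element of $H^+$. The word $\mu_1\cdots\mu_n$ is reduced, so all $\mu_i$ lie in $\cM_0$. Write $e_i=f_ij_i$, where $\{f_i\}=\mu_i\cap W$ and $j_i$ lies in $A$ or $C$. Let $L_i$ be the sum of the distances $d_E(e_h,e_{h+1})$ for $\max\{0,i-m\}\leq h<i$.

We claim that $d_E(e_i,W)\lesssim L_i$. This is clear if $i\leq m$. Otherwise $\mu_{i-m}\cdots\mu_i$ is a reduced word of length $m+1$. Two mirrors of $\cM_0$ of different types generate a dihedral group in which reduced words have length at most $m$. So this word contains two distinct mirrors $\mu_a$ and $\mu_b$ of the same type. Then $f_a\neq f_b$ and $e_a^{-1}e_b=j_a^{-1}(f_a^{-1}f_b)j_b$. By Lemma~\ref{lem:wedge}\eqref{W:free}, $|j_a|\lesssim d_E(e_a,e_b)\leq L_i$, and the claim follows.

For any $f\in W$ we have $e_i^{-1}f=j_i^{-1}(f_i^{-1}f)$, so the same lemma gives $|j_i|\lesssim d_E(e_i,W)\lesssim L_i$. Now $\sum_iL_i$ is at most $m$ times the cost. Thus replacing every $e_i$ by $f_i$ multiplies the cost by at most a constant. Since $W$ is undistorted in $E$, the new itinerary gives a word of comparable length in the generators of $H^+$.
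\end{proof}

\begin{lemma}\label{lem:iso}
Suppose that $gh'=hg'$, where $h,h'\in H^+$, $g\notin H^+$, and $|g|,|g'|\leq\delta$. Then $h=h_1fh_2$ with $f\in W$, $h_1,h_2\in H^+$, and $|h_1|,|h_2|\lesssim\delta$.
\end{lemma}
\begin{proof}
In $U\rtimes E$ write $g=ue$, $g'=u'e'$, $h=vf$, and $h'=v'f'$. Then $|e|\leq\delta$ and $|u|,|u'|\leq2\delta$, and
\begin{equation}\label{eq:v}
v=u\cdot(ev'e^{-1})\cdot(fu'f^{-1})^{-1}.
\end{equation}

First suppose that $e\notin W$. Applying $\varrho$ to \eqref{eq:v} gives
\[h=\varrho(u)\,\varrho(ev'e^{-1})\cdot f\cdot\varrho(u')^{-1}.\]
By \eqref{eq:sub} it suffices to bound the length of $\varrho(ev'e^{-1})$. This element is a product of mirrors that meet both $W$ and $eW$. If $f_1J=ef_2J$ is such a mirror, with $f_1,f_2\in W$, then $e=f_1jf_2^{-1}$ for some nontrivial $j\in J$. By Lemma~\ref{lem:wedge}\eqref{W:free}, $f_1$ is determined by $e$ and $J$, and $|f_1|\lesssim\delta$. So there is at most one such mirror of each type, and each has length $O(\delta)$ in $K^+$. Every element of the group they generate is a product of at most $m$ of them.

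Now suppose that $e\in W$. Then $u\notin U_0$ and $ev'e^{-1}\in U_0$. By \eqref{eq:v}, the elements $u$ and $fu'f^{-1}$ lie in the same double coset of $U_0$. Let $u_0\neq1$ be its shortest element. Write $u=b_1u_0b_1'$ and $fu'f^{-1}=b_2u_0b_2'$ as in Fact~\ref{fact:cox}\eqref{C:double}. Then
\[h=b_1v_0\cdot f\cdot(f^{-1}b_2f)^{-1}\quad\text{for some }v_0\in U_0\cap u_0U_0u_0^{-1}.\]
Since $b_1$ is a prefix of $u$ and $f^{-1}b_2f$ is a prefix of $u'$, it suffices to bound $|v_0|$.

Fix a generator $\nu$ that is a prefix of $u_0$. By minimality, $\nu\notin\cM_0$. Suppose that $\mu u_0=u_0\mu'$ with $\mu,\mu'\in\cM_0$. Both $\mu$ and $\nu$ are prefixes of this element. By Fact~\ref{fact:cox}\eqref{C:descent}, they have different types, and $\mu u_0$ has a reduced word beginning $\mu\nu\mu$. Thus $u_0$ has a reduced word beginning $\nu\mu$. So $\mu$ is a prefix of $\nu u_0$, and is a letter of a reduced word for $u$. Two different choices of $\mu$ would have the same type and would both be prefixes of $\nu u_0$, contrary to Fact~\ref{fact:cox}\eqref{C:descent}. Hence $v_0$ is trivial or equal to the unique such $\mu$, and $|v_0|\leq|u|$ by \eqref{eq:sub}.
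\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polygon}]
We have proved \eqref{P:ft}, and \eqref{P:undist} follows from Lemma~\ref{lem:undist} by passing to finite index. For \eqref{P:iso}, translate the two points to $1$ and $h\in H$. Lemma~\ref{lem:iso} gives $h=h_1fh_2$. Write $h_1=h_0\omega_i$ with $h_0\in H$. Then $h=h_0f_i\cdot\omega_ih_2$, so the side segment from $h_0$ to $h_0f_i$ has the required endpoints.
\end{proof}

\section{Reduction to relation schemes}\label{sec:schemes}
In this section and the next we fix the following data:
\begin{itemize}
\item A group $G$ with a finite generating set $X$.
\item A number $\beta\geq2$, and a divide and conquer procedure over $\Omega$ with language $\Lambda$ whose parameters satisfy $N\lambda^\beta<1$.
\item A function $S\colon[1,\infty)\to[1,\infty)$ with $S(n)/n$ nondecreasing, and a reduction in time $S$ of the word problem of $G$ to $\Lambda$.
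\end{itemize}
By unrolling, we may assume that
\begin{equation}\label{eq:100}
100N\lambda^\beta<1.
\end{equation}

\subsection{From machines to clauses}
Represent each tape by two stacks with bottom markers, and keep the state on a further stack. The procedure and the reduction are then both simulated, with linear overhead, by one rewriting system on tuples of strings over a finite alphabet $\Delta$. Each of its finitely many instructions replaces, in every component, a specified prefix of length at most 1 by a specified string of length at most 2.

Write $\mathbf a\to^\tau\mathbf b$ if $\tau$ steps can transform $\mathbf a$ into $\mathbf b$. Concatenate tuples componentwise. If $\mathbf a\to^\tau\mathbf b$, then $\mathbf{ae}\to^\tau\mathbf{be}$ for every tuple of strings $\mathbf e$. Conversely, $\tau$ steps inspect only the top $\tau$ letters of each stack, so:
\begin{equation}\label{eq:trunc}
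\parbox{.85\textwidth}{If $\mathbf a\to^\tau\mathbf b$, then $\mathbf a=\mathbf a'\mathbf e$ and $\mathbf b=\mathbf b'\mathbf e$, where $\mathbf a'\to^\tau\mathbf b'$ and all components of $\mathbf a'$ and $\mathbf b'$ have length at most $3\tau$.}
\end{equation}

Let $\Delta$ contain $\Omega$ and a set $\bar X$ of letters standing for the elements of $X^{\pm1}$. Let $\mathbf I(x)$ and $\mathbf I'(x)$ be the initial configurations of the procedure and of the reduction on input $x$. Arrange that a run with output $x_1,\dots,x_j$ ends in the configuration
\[\mathbf O_j(x_1,\dots,x_j)=(\mathrm{halt}_j,\ x_1\$,\dots,x_j\$,\ \$,\dots,\$),\]
and that the state $\mathrm{halt}_j$ is not reached in any other way.

Let $F$ be the free group on $\Delta$, so that strings are its positive elements. Let $\pi\colon F\to G$ send the letters of $\bar X$ to the elements they stand for, and all other letters to 1.

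An \emph{atom} is a formal expression consisting of one of the predicates below, applied to arbitrary elements of $F$. The following atoms are \emph{true}, and all others are \emph{false}.
\begin{itemize}
\item $\Eq(u,u)$, for $u\in F$.
\item $\Str_\Theta(u)$, for $u\in\Theta^*$. Here $\Theta$ is one of $\Delta$, $\Omega$, and $\bar X$.
\item $\Run(c,\mathbf a,\mathbf b)$, when all entries are strings and $\mathbf a\to^{|c|}\mathbf b$.
\item $\Acc(x)$, for $x\in\Lambda$.
\item $\Null(u)$, when $\pi(u)=1$.
\end{itemize}

Consider the following finite list of \emph{clauses}, each with its conclusion on the left and its premises on the right. In them $\nu=1000$, the index $i$ takes all meaningful values, there is one clause (A) for each $0\leq j\leq N$, and $\Eq$ and $\Str$ are applied to tuples componentwise.
\begin{align}
\Eq(u,u)&\Leftarrow\text{(no premises)}\tag{E}\\
\Str_\Theta(u_1\cdots u_\nu)&\Leftarrow\Str_\Theta(u_i)\tag{S}\\
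\Run(c_1\cdots c_\nu,\mathbf a_1\mathbf e_1,\mathbf b_\nu\mathbf e_\nu)&\Leftarrow\Run(c_i,\mathbf a_i,\mathbf b_i),\ \Str_\Delta(\mathbf e_i),\ \Eq(\mathbf b_i\mathbf e_i,\mathbf a_{i+1}\mathbf e_{i+1})\tag{R}\\
\Acc(x)&\Leftarrow\Str_\Omega(x),\ \Run(c,\mathbf I(x),\mathbf O_j(x_1,\dots,x_j)),\ \Acc(x_i)\tag{A}\\
\Null(u)&\Leftarrow\Str_{\bar X}(u),\ \Run(c,\mathbf I'(u),\mathbf O_1(x)),\ \Acc(x)\tag{N}
\end{align}
Each clause is \emph{valid}: whenever elements of $F$ are substituted for its variables so that the premises are true, the conclusion is true. Note that $\Null$ never occurs in a premise.

\subsection{From clauses to a small cancellation group}
Let $\Pi$ be the free product of $G$, $F$, and finitely many infinite cyclic groups, whose generators we call \emph{markers}. Length in $\Pi$ means word length with respect to $X$, $\Delta$, and the markers. A \emph{label} for a tuple $(u_1,\dots,u_n)\in F^n$ is a product
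\[\mathsf m_0u_1\mathsf m_1\cdots u_n\mathsf m_n\]
with distinct markers $\mathsf m_i$. The \emph{code word} $[P]$ of an atom $P$ is a product of 100 labels for its tuple of arguments. The $i$-th label uses markers reserved for the predicate of $P$ and the index $i$.

Consider a clause with tuple of variables $v$, conclusion $P_0$, and premises $P_1,\dots,P_j$. Associate to it the word
\begin{equation}\label{eq:Phi}
\Phi(v):=\Bigl(\prod_{i=1}^{100}g_i(v)\,[P_1]\cdots[P_j]\,g_i(v)^{-1}\Bigr)[P_0]^{-1}.
\end{equation}
Here $g_i(v)$ is a label for the tuple $(v,\dots,v)$, using markers reserved for the clause and the index $i$. The number of copies of $v$ depends only on the clause. Choose it so that, for every $v$, the element $g_i(v)$ has at least the length of $[P_0]$ and at least as many syllables.

Define the \emph{value} of an atom by $\val(\Null(u))=\pi(u)$ and, for the other predicates, by $\val(P)=1$ if $P$ is true and $\val(P)=[P]$ if $P$ is false. Let $\hG$ be the quotient of $\Pi$ by the following set $\cR$ of relators, which we spell geodesically.
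\begin{enumerate}
\item[(i)] $[P]\val(P)^{-1}$, for every atom $P$ that is true or has predicate $\Null$.
\item[(ii)] The result of replacing each code word in $\Phi(v)$ by its value, for every clause and every $v$ that makes some premise false.
\end{enumerate}

By a \emph{scheme} we mean one of the finitely many words \eqref{eq:Phi}, or the word
\begin{equation}\label{eq:mult}
[\Null(u)]\,[\Null(u')]\,[\Null(uu')]^{-1}.
\end{equation}
Each scheme is a fixed word in constants, variables, and inverses of variables. It is trivial in $\hG$ for all values of the variables in $F$. Indeed, $[P]=\val(P)$ in $\hG$ for every atom $P$, which settles \eqref{eq:mult}. For \eqref{eq:Phi}, use (ii) if some premise is false, and use validity of the clause otherwise.

\begin{lemma}\label{lem:green}
The normal form of every nontrivial element of $\ker(\Pi\to\hG)$ contains a string $y$ of consecutive syllables with the following properties. It begins and ends with a marker or an inverse marker. For some $y'$, the word $yy'$ is a cyclic permutation of an element of $\cR^{\pm1}$. The word $y'$, and each syllable of $y$, has length at most $|y|/3$.

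Moreover, $[\Acc(x)]=1$ in $\hG$ only if $x\in\Lambda$.
\end{lemma}
\begin{proof}
Every relator has the form $B_1\cdots B_{100}B_0$. The \emph{blocks} $B_1,\dots,B_{100}$ are the labels in case (i) and the conjugates in case (ii), and $B_0$ is the inverse of a value. The blocks begin and end with markers or their inverses, and no syllables merge in the cyclic word. All blocks of one relator have the same length $\ell$ and the same number $b\geq2$ of syllables. The tail $B_0$ has length at most $\ell$ and at most $b$ syllables.

We claim that, for $1\leq i<100$, the word $B_iB_{i+1}$ occurs only once in the cyclic words of $\cR^{\pm1}$. In case (i), the label $B_i$ determines the atom. The only code words that survive in relators (ii) are those of false atoms whose predicate is not $\Null$, so $B_i$ does not occur there. In case (ii), $B_iB_{i+1}$ contains $g_i(v)^{-1}g_{i+1}(v)$. This determines the clause, the tuple $v$, and the position, and it does not occur in the inverse relator.

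So a piece does not contain any $(B_iB_{i+1})^{\pm1}$ between its first and last syllables, and it has fewer than $5b+2\leq6b$ syllables. The symmetrization of $\cR$ therefore satisfies $C'(3/50)$ over the free product. By Greendlinger's lemma \cite[Theorem~V.9.3]{LS}, the normal form of a nontrivial element of the kernel contains more than a $(1-9/50)$--fraction of the syllables of a symmetrized relator, consecutively. After we discard the first and last of these, the omitted part of the relator has fewer than $20b$ syllables, so it meets at most 21 blocks.

Let $y$ run from the first to the last of the whole blocks that remain. Then $|y|\geq79\ell$, while the complement $y'$ has length at most $22\ell$. Finally, $y$ contains some $(B_iB_{i+1})^{\pm1}$, and the code word of a false $\Acc$--atom does not.
\end{proof}

An \emph{$F$--segment} in $\hG$ is a map $\tau\mapsto g\,u(\tau)$ on $[0,1]$, with $g\in\hG$ and $u\in F$.

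\begin{prop}\label{prop:Ghat}\hfill
\begin{enumerate}
\item\label{G:emb} $G$ and $F$ embed isometrically in $\hG$.
\item\label{G:ft} The $F$--segments have the fellow traveller property.
\item\label{G:dehn} Every null word of length $n$ in $\hG$ is assembled from words of total length at most $6n$, each of which is freely trivial, a null word of $G$, or a cyclic permutation of an element of $\cR^{\pm1}$.
\end{enumerate}
\end{prop}
\begin{proof}
Call $e\in\Pi$ \emph{minimal} if it is shortest among the elements with its image in $\hG$. A minimal element contains no string $y$ as in Lemma~\ref{lem:green}, since $y$ could be replaced by $y'^{-1}$.

Let $g$ lie in $G$ or $F$, and let $e$ be minimal with the same image. If $e\neq g$, then $eg^{-1}$ contains a string $y$. As $y$ begins and ends with markers, it lies in $e$, which is impossible. This proves \eqref{G:emb}.

For \eqref{G:ft}, suppose that $eu_2e'=u_1$ in $\hG$, where $u_1,u_2\in F$, and $e$ and $e'$ are minimal of length at most $\delta$. If $e\in F$, then both segments lie in one coset of $F$, which is an isometrically embedded tree, and we are done. Otherwise we show that $|u_2|\leq3\delta$. Then $|u_1|\leq5\delta$, which suffices.

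Assume that $|u_2|>2\delta$. Write $e=e_0f$ and $e'=f'e_0'$, where $f,f'\in F$, the element $e_0\neq1$ does not end with an $F$--syllable, and $e_0'$ does not begin with one. Put $u=fu_2f'\neq1$. Then $e_0ue_0'u_1^{-1}$ is a nontrivial element of the kernel, so it contains a string $y$. This string lies neither in $e_0$ nor in $e_0'$. So it consists of the syllable $u$ together with parts of $e_0$ and $e_0'$. Thus $3|u|\leq|y|\leq|u|+2\delta$, which gives $|u|\leq\delta$ and $|u_2|\leq3\delta$.

We prove \eqref{G:dehn} by induction on $n$. Split the null word $w$ into maximal subwords from single free factors. If one of these is trivial in its factor, then $w$ is obtained by inserting it into a shorter null word. Otherwise these subwords spell the syllables of the normal form, and $w=w'\tilde yw''$, where $\tilde y$ spells a string $y$ from Lemma~\ref{lem:green}. The null word $w'y'^{-1}w''$ is shorter than $w$ by at least $2|\tilde y|/3$. To recover $w$ from it, insert $yy'$, and then respell each syllable of $y$ by inserting a null word of its factor. The inserted words have total length at most $4|\tilde y|$.
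\end{proof}

\section{Constructing fillings}\label{sec:fill}
Both main theorems will follow from the next one.

\begin{thm}\label{thm:C}
Given the data fixed in Section~\ref{sec:schemes}, there are a finitely presented group $\Gamma$ and a constant $\kappa$ with the following properties.
\begin{enumerate}
\item $G$ is an undistorted subgroup of $\Gamma$.
\item For all integers $1\leq r\leq n$, every null word $w$ of length at most $n$ in $\Gamma$ satisfies
\[\Area_{\kappa r}(w)\leq\kappa\bigl(S(\kappa n)/r\bigr)^\beta.\]
\item\label{C:lang} There is a map from $\Omega^*$ to words in $\Gamma$, computable in linear time, under which $\Lambda$ is the preimage of the set of null words.
\end{enumerate}
\end{thm}

\subsection{The group}
List the schemes as $\Phi_1,\dots,\Phi_M$. Choose $k$ so that each has at most $k$ variables, and put $W=F^k$. Let $H\leq K$ be given by Theorem~\ref{thm:polygon}, with $m$ at least the number of occurrences of variables in any scheme.

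Write $\Phi_j(v)=c_0v_{i_1}^{\epsilon_1}c_1\cdots v_{i_s}^{\epsilon_s}c_s$, where $v=(v_1,\dots,v_k)\in W$, the $c_h$ are constants, and $\epsilon_h=\pm1$. Put $b_h=c_0\cdots c_{h-1}$. Define $\varphi_j\colon H\to\hG$ as follows. On $W_{2h-1}$ if $\epsilon_h=1$, and on $W_{2h}$ if $\epsilon_h=-1$, it is the homomorphism
\[v\mapsto b_hv_{i_h}b_h^{-1}.\]
On the remaining $W_i$ it is trivial. The relator of \eqref{eq:H} for $v$ is sent to a word freely equal to $\Phi_j(v)\Phi_j(1)^{-1}$, so $\varphi_j$ is well defined.

Let $V:=K\times\hG$, and let $H_j\leq V$ be the graph of $\varphi_j$. Take copies $K_1,\dots,K_M$ of $K$. Define $\Gamma$ by amalgamating each $K_j$ with $V$, identifying $h\in H\leq K_j$ with $(h,\varphi_j(h))\in H_j$. Generate $\Gamma$ by the generators of $K$, $\hG$, and the $K_j$. Since $\hG\leq\Gamma$, Theorem~\ref{thm:C}\eqref{C:lang} holds for the map $x\mapsto[\Acc(x)]$, by Lemma~\ref{lem:green}.

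We work in the usual tree of spaces $\cX$. Take disjoint Cayley graphs for the left cosets of $V$ and of the $K_j$, and call them \emph{$V$--spaces} and \emph{$K$--spaces}. For all $g\in\Gamma$ and all $j$, join the copies of $g$ in $gV$ and $gK_j$ by an edge, called a \emph{rung}. The rungs between two adjacent vertex spaces are indexed by a coset of some $H_j$, which we call an \emph{edge coset}. Collapsing the rungs gives the Cayley graph of $\Gamma$, and the area of a loop in $\cX$ means that of its image. Every null word of length $n$ lifts to a loop of length at most $3n$ based in the space $V$.

\begin{lemma}\label{lem:spaces}
The vertex groups, the $H_j$, and $G$ are undistorted in $\Gamma$. In each vertex space, the side segments of the incident edge cosets have the fellow traveller property.
\end{lemma}
\begin{proof}
The projection $V\to K$ and the identifications $K_j\to K$ agree on the edge groups, so they define a homomorphism $\psi\colon\Gamma\to K$. Hence $K_j$ is undistorted, and so is $H_j$, by Theorem~\ref{thm:polygon}\eqref{P:undist}. A path that leaves a $V$--space must return through the same edge coset, so each such excursion can be replaced by a path of comparable length within the $V$--space. Thus $V$ is undistorted, and so is $G$, by Proposition~\ref{prop:Ghat}\eqref{G:emb}.

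For $K$--spaces the second claim is Theorem~\ref{thm:polygon}\eqref{P:ft}. In $V$, the first coordinate of a side segment is a side segment of $K$, and the second is uniformly close to an $F$--segment, possibly constant. So the claim follows from Theorem~\ref{thm:polygon}\eqref{P:ft} and Proposition~\ref{prop:Ghat}\eqref{G:ft}.
\end{proof}

Fix an integer $r\geq1$. No implied constant below depends on $r$. At finitely many places in the proof we call loops of length $O(r)$ \emph{short}. Choose $\kappa\geq4$ larger than all of those implied constants, and write $\Area$ for $\Area_{\kappa r}$, so that short loops have area at most 1. Put
\[f(\ell):=(S(\ell)/r)^\beta.\]
Then $f(\ell)/\ell^2$ is nondecreasing, so $f$ is superadditive. Also $f(\ell)\geq(\ell/r)^2$ for $\ell\geq r$.

\subsection{Base case: loops near one vertex space}
A null word of length $\ell$ in $K$ or in a $K_j$ has area $O(1+(\ell/r)^2)$. To see this, join one of its points by $\CAT(0)$ geodesics to points spaced $r$ apart along it. Neighboring geodesics are $O(r)$--close, so each strip between them is cut into $O(1+\ell/r)$ short loops.

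Sorting a word of length $\ell$ in $V$ into a word of $K$ followed by a word of $\hG$ also costs $O(1+(\ell/r)^2)$. Sort each of $\lceil\ell/r\rceil$ subwords with one short loop, and then use short commutators.

\begin{lemma}\label{lem:schemearea}
$\Area(\Phi_j(v))\lesssim1+(|v|/r)^2$ for all $j$ and all $v\in W$.
\end{lemma}
\begin{proof}
Let $\rho$ be the relator of \eqref{eq:H} for $v$. It has length $2m|v|$. Spelled in $K_j$, it has area $O(1+(|v|/r)^2)$. Using one short loop for every $r$ letters, respell it in $V$, replacing each generator $h$ of $H$ by a fixed word for $h$ in $K$ followed by the word defining $\varphi_j(h)$. Sort the result and fill its $K$--part. What remains is freely equal to $\Phi_j(v)\Phi_j(1)^{-1}$, and $\Phi_j(1)$ is short.
\end{proof}

In particular, if $v$ makes all the premises $P_1,\dots,P_j$ of a clause true, then its conclusion $P_0$ satisfies
\begin{equation}\label{eq:step}
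\Area([P_0])\leq O\bigl(1+(|v|/r)^2\bigr)+100\sum_{i=1}^j\Area([P_i]).
\end{equation}

\begin{lemma}\label{lem:atoms}
Let $\ell\geq r$.
\begin{enumerate}
\item If $P$ is a true atom whose predicate is not $\Null$, with arguments of total length at most $\ell$, then $\Area([P])\lesssim(\ell/r)^\beta$.
\item Every null word of $G$ of length at most $\ell$ has area $O(f(\ell))$.
\item There is a constant $C_0$ such that every null word of length at most $\ell$ in a vertex group has area $O(f(C_0\ell))$.
\end{enumerate}
\end{lemma}
\begin{proof}
We apply \eqref{eq:step} and Fact~\ref{fact:rec} to the predicates in turn. Each recursion stops at size $\ell_0=1000r$, where the words in question are short.

Clause (E) gives the bound $O((\ell/r)^2)$ for $\Eq$. For $\Str$, split a string of length $\ell\geq1000$ into 1000 strings of length at most $\ell/500$, and use (S). Since $100\cdot1000/500^2<1$, we get the same bound.

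Call a true atom $\Run(c,\mathbf a,\mathbf b)$ \emph{tight} if all components of $\mathbf a$ and $\mathbf b$ have length at most $3|c|$. Given any true $\Run$--atom, split its computation into 1000 nearly equal parts and apply \eqref{eq:trunc} to each. This exhibits the atom as the conclusion of an instance of (R) with true premises. The variables have total length linear in the size of the atom, and the $\Run$--premises are tight, with $|c_i|\leq\lceil|c|/1000\rceil$. So tight atoms, measured by $|c|$, satisfy the same recurrence as $\Str$--atoms. One more application of (R) gives the bound $O((\ell/r)^2)$ for all true $\Run$--atoms.

For $x\in\Lambda$, choose a successful run whose calls lie in $\Lambda$, and use (A). The variables have total length $O(|x|+1)$, and there are at most $N$ premises $\Acc(x_i)$, each with $|x_i|\leq\lambda|x|$. By \eqref{eq:100} we get the bound $O((\ell/r)^\beta)$. This proves (1).

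For $u\in F$, let $\bar u$ be the word over $X^{\pm1}$ obtained by applying $\pi$ letter by letter. Halve $u$ and use the scheme \eqref{eq:mult}. Since $2\cdot(2/3)^2<1$, Lemma~\ref{lem:schemearea} and Fact~\ref{fact:rec} give
\begin{equation}\label{eq:null}
\Area\bigl([\Null(u)]\,\bar u^{-1}\bigr)\lesssim1+(|u|/r)^2.
\end{equation}
A null word of $G$ of length at most $\ell$ is $\bar u$ for a string $u\in\bar X^*$ of the same length. The reduction supplies an instance of (N) with conclusion $\Null(u)$, with true premises, and with variables of total length $O(S(\ell))$. Now (2) follows from (1), \eqref{eq:step}, and \eqref{eq:null}.

By (1), (2), and \eqref{eq:null}, a relator of type (i) of length at most $\ell$ has area $O(f(2\ell))$. A relator of type (ii) of length at most $\ell$ has $|v|\leq\ell$, and it differs from $\Phi(v)$ by boundedly many relators of type (i), each of length $O(\ell)$. So for some constant $C$, all relators of length at most $\ell$ have area $O(f(C\ell))$. Proposition~\ref{prop:Ghat}\eqref{G:dehn}, Lemma~\ref{lem:assemble}, and the superadditivity of $f$ now give the bound in (3) for null words of $\hG$. We have already treated $K$ and the $K_j$, and sorting takes care of $V$.
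\end{proof}

The \emph{star} of a $K$--space is its union with the adjacent $V$--spaces and the rungs to them. A loop is \emph{shallow} if it lies in one star.

\begin{lemma}\label{lem:shallow}
There is a constant $C_1$ such that, for $\ell\geq r$, every shallow loop of length at most $\ell$ has area $O(f(C_1\ell))$.
\end{lemma}
\begin{proof}
We may assume that the loop meets the $K$--space. Each excursion into a $V$--space has its endpoints in one edge coset, so it represents the same element as a word of comparable length in the generators of $H$. Replace the excursions by these words, spelled in the $K$--space. The original loop is assembled from the resulting loop, relations of bounded length that respell generators of $H$, and one null word of $V$ for each excursion. These have total length $O(\ell)$. Apply Lemma~\ref{lem:assemble} and Lemma~\ref{lem:atoms}(3).
\end{proof}

\subsection{Escapes and their traces}
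Fix $n\geq r$ and a loop $\gamma$ in $\cX$ of length at most $3n$, based in the space $V$. Root the Bass--Serre tree at that space.

An \emph{escape} is a subpath $\eta$ of $\gamma$ that begins by crossing a rung from a $V$--space to a $K$--space farther from the root, and ends at its first return to that $V$--space. We speak of these as the $V$--space and the $K$--space of $\eta$. The endpoints of $\eta$ lie in the edge coset between them. Two escapes are nested or have disjoint interiors. The \emph{children} of $\eta$ are the maximal escapes properly contained in it.

Among the side segments in the edge coset of $\eta$, choose $\sigma_\eta$ to minimize the larger of the two distances from its endpoints to the corresponding endpoints of $\eta$. Call the minimum $\varepsilon(\eta)$. Constant segments show that $\varepsilon(\eta)\leq|\eta|$. The \emph{trace} of $\eta$ is the path in its $V$--space that follows a geodesic from the start of $\eta$ to $\sigma_\eta(0)$, then follows $\sigma_\eta$, and then follows a geodesic to the end of $\eta$. Since the $W_i$ and the vertex groups are undistorted, the trace has length $O(|\eta|)$. Let $\hat\eta$ be the loop formed by $\eta$ and the reverse of its trace.

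The next lemma is where isolation is used.

\begin{lemma}\label{lem:link}
Let $\eta'$ be a child of $\eta$, and let $\delta=|\eta|-|\eta'|$. Then $\varepsilon(\eta),\varepsilon(\eta')\lesssim\delta$. For each $\tau$, the points $\sigma_\eta(\tau)$ and $\sigma_{\eta'}(\tau)$ are joined by a path of length $O(\delta)$ in the star of the $K$--space of $\eta$.
\end{lemma}
\begin{proof}
Let $x_0,y_0$ be the endpoints of $\eta$, and let $x_2,y_2$ be those of $\eta'$. Let $x_1$ be the last point of $\eta$ in its $K$--space before $\eta'$, and let $y_1$ be the first such point after $\eta'$. The $x_i$ are within $\delta$ of each other, and so are the $y_i$. Each pair $x_i,y_i$ lies in an edge coset $Q_i$.

The cosets $Q_0$ and $Q_1$ are distinct cosets of $H$ in one $K$--space. By Theorem~\ref{thm:polygon}\eqref{P:iso}, for $i=0,1$ the pair $x_i,y_i$ is within $O(\delta)$ of the endpoints of a side segment in $Q_i$.

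The homomorphism $\psi\colon\Gamma\to K$ maps each edge coset onto a coset of $H$ by a uniformly biLipschitz bijection that matches up the side segments. If $\psi(Q_2)\neq\psi(Q_1)$, then $\psi(x_2)$ and $\psi(y_2)$ are within $O(\delta)$ of the endpoints of a side segment in $\psi(Q_2)$, by Theorem~\ref{thm:polygon}\eqref{P:iso}. If $\psi(Q_2)=\psi(Q_1)$, then the same is true of the image of the side segment in $Q_1$. In either case, pull the segment back to $Q_2$.

This proves the first claim. For the second, apply the fellow traveller property of Lemma~\ref{lem:spaces} twice. In the $K$--space, compare $\sigma_\eta$ with the side segment in $Q_1$. In the $V$--space of $\eta'$, compare that segment with $\sigma_{\eta'}$.
\end{proof}

\begin{lemma}\label{lem:replace}
Replacing escapes with disjoint interiors by their traces, within a subpath of $\gamma$ of length at most $\ell$, costs area at most $O(1+\ell/r)+\sum\Area(\hat\zeta)$. The sum is over those of the escapes $\zeta$ that are longer than $r$.
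\end{lemma}
\begin{proof}
At most $\ell/r$ of the escapes are longer than $r$. Cut the rest of the path into $O(1+\ell/r)$ subpaths of length at most $2r$, without cutting any of the given escapes. Each subpath differs from its modification by a short loop.
\end{proof}

\subsection{Inductive step: enfilades and branching}
All shallow loops below have length $O(n)$. Put $\Psi:=f(C_2n)/n^2$ for a sufficiently large constant $C_2$. By Lemma~\ref{lem:shallow} and the monotonicity of $f(\ell)/\ell^2$, those of length $O(\ell)$, where $r\leq\ell\leq3n$, have area $O(\Psi\ell^2)$. Also $\Psi r^2\geq1$.

\begin{prop}\label{prop:escape}
There is a constant $C_3$ such that $\Area(\hat\eta)\leq C_3\Psi|\eta|^2$ for every escape $\eta$ longer than $r$.
\end{prop}
\begin{proof}
We argue by induction on $L=|\eta|$. Form the chain $\eta=\eta_0\supset\eta_1\supset\dots\supset\eta_s$ in which each term is a longest child of the previous one, and $s\geq0$ is maximal subject to $|\eta_s|\geq L-r$. Let $\zeta$ be a longest child of $\eta_s$, with the convention that $|\zeta|=0$ if there is none. Put $\delta=L-|\zeta|$. Then $\delta>r$, so $L/r\leq\Psi L\delta$.

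\emph{The enfilade from $\eta$ to $\eta_s$.} Suppose that $s\geq1$. The differences $|\eta_i|-|\eta_{i+1}|$ sum to at most $r$. Adding up the estimates of Lemma~\ref{lem:link}, we find that $\sigma_\eta$ and $\sigma_{\eta_s}$ are $O(r)$--close, however large $s$ is. Also $\varepsilon(\eta),\varepsilon(\eta_s)\lesssim r$. The two traces and the two subpaths of $\eta$ outside $\eta_s$ form a loop. Paths joining $\sigma_\eta$ to $\sigma_{\eta_s}$ at $O(L/r)$ equally spaced times cut it into short loops. So
\[\Area(\hat\eta)\leq\Area(\hat\eta_s)+O(L/r).\]

\emph{The children of $\eta_s$.} In $\hat\eta_s$, replace all children of $\eta_s$ by their traces. By Lemma~\ref{lem:replace} this costs $O(L/r)+\sum\Area(\hat\zeta')$, where $\zeta'$ ranges over the children longer than $r$. The result is a shallow loop of length $O(L)$. We claim that it has area $O(\Psi L\delta)$.

If there are no children, then $\delta=L$ and the claim is immediate. Otherwise the loop consists of the traces of $\eta_s$ and $\zeta$, joined by two paths of length $O(\delta)$. By Lemma~\ref{lem:link}, paths of length $O(\delta)$ within the star cut it into $O(L/\delta)$ shallow loops of length $O(\delta)$. Each has area $O(\Psi\delta^2)$, which proves the claim.

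Altogether there is a constant $C_3$, independent of the induction, with
\[\Area(\hat\eta)\leq C_3\Psi L\delta+\sum\Area(\hat\zeta').\]
Since $\sum|\zeta'|^2\leq|\zeta|\sum|\zeta'|\leq(L-\delta)L$, the induction hypothesis bounds the right side by $C_3\Psi L^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Replace the maximal escapes of $\gamma$ by their traces. By Lemma~\ref{lem:replace} and Proposition~\ref{prop:escape}, this costs $O(\Psi n^2)$. The result is a loop of length $O(n)$ in the space $V$, which also has area $O(\Psi n^2)$. Thus $\Area(\gamma)\lesssim f(C_2n)$. This is (2), after enlarging $\kappa$. Taking $r=1$ shows that the null words of length at most $\kappa$ present $\Gamma$. Items (1) and (3) were proved above.
\end{proof}

\section{Machines with one tape}\label{sec:tape}
A \emph{one-tape machine} receives its input on its only tape. A \emph{two-stack machine} has a finite control and two stacks, and receives its input, above an end marker, on the first stack. All machines are nondeterministic. A machine accepts its language \emph{in time $O(T)$} if every accepted input of length $n$ has an accepting run of $O(T(n))$ steps. Two stacks simulate one tape with linear overhead.

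\begin{lemma}\label{lem:twostack}
If $G$ is a finitely generated subgroup of a finitely presented group with Dehn function $\preceq n^\alpha$, where $\alpha\geq1$, then a two-stack machine accepts the word problem of $G$ in time $O(n^\alpha)$.
\end{lemma}
\begin{proof}
Rewrite the input as a word $w$ in the generators of the overgroup. If $w$ is null, then cutting open a van Kampen diagram shows that $w$ is freely equal to a word $u_1\rho_1u_2\cdots\rho_ju_{j+1}$ of length $O(n^\alpha)$. Here the $\rho_i$ are cyclic permutations of relators or their inverses, and $u_1\cdots u_{j+1}$ is freely trivial \cite[Lemma~1]{OS01}. Guess this word letter by letter. Use one stack to reduce it against $w$, and the other to reduce $u_1\cdots u_{j+1}$.
\end{proof}

We need two consequences of the planar separator theorem, for a planar graph with $n$ vertices and degree at most 3. First, for each $b\geq1$, deleting $O(n/b)$ vertices leaves components with at most $b^2$ vertices each \cite[Theorem~2]{LT80}. Second, the vertices can be ordered so that every initial segment is left by $O(\sqrt n)$ edges. For this, list a separator of size $O(\sqrt n)$ \cite{LT79}, and then recursively list the two sides, each of size at most $2n/3$. The next lemma is a variant of Frederickson's division of a planar graph \cite{Fre}.

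\begin{lemma}\label{lem:partition}
In a planar graph of degree at most 3, say that a set of vertices has \emph{order $s$} if it has at most $s^2$ elements and at most $s$ edges leave it. There is an absolute constant $c$ such that, whenever $k\geq2$ and $s\geq ck$, every set of order $s$ can be partitioned into at most $ck^2$ sets of order $s/k$.
\end{lemma}
\begin{proof}
Let $6\leq b\leq s$. Delete $O(s^2/b)$ vertices of the set so that the remaining components have at most $b^2$ vertices. Mark the edges that leave the set or meet a deleted vertex. There are $O(s^2/b)$ of them. Order each component as above, list the components one after another, and list the deleted vertices last.

Cut this list into $O(s^2/b^2)$ intervals, each containing at most $b^2$ vertices and meeting at most $b$ marked edges. An unmarked edge that leaves an interval crosses one of its two ends within a single component. So $O(b)$ edges leave each interval. Take $b=s/(c_0k)$ for a large absolute constant $c_0$.
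\end{proof}

\begin{prop}\label{prop:planar}
Suppose that a two-stack machine accepts $L$ in time $O(n^\alpha)$, where $\alpha\geq2$. For all $\alpha'>\alpha$ and $\beta>2$, the language $L$ reduces in time $n^{\alpha'/2}$ to the language of a divide and conquer procedure with $N\lambda^\beta<1$.
\end{prop}
\begin{proof}
We may assume that each instruction pushes or pops at most one symbol, and that the machine accepts with both stacks empty. Regard the initial stack $x=x_1\cdots x_n$ as having been pushed at times $1,\dots,n$.

A \emph{record} describes a purported step. It consists of a time $i\geq1$, an instruction from a state $q$ to a state $q'$, and integers $p_1,p_2,p_1',p_2'\geq0$. The integers $p_j$ and $p_j'$ stand for the times at which the top symbol of stack $j$ was pushed, before and after the step, with 0 for an empty stack. We require $p_j'=i$ if the step pushes on stack $j$, and $p_j'=p_j$ if it leaves that stack alone. A record exchanges \emph{messages} as follows.
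\begin{itemize}
\item It receives $(i-1,q,p_1,p_2)$ and sends $(i,q',p_1',p_2')$.
\item If it pushes $a$ on stack $j$, it sends $\langle j,i,a,p_j\rangle$.
\item If it pops $a$ from stack $j$, it receives $\langle j,p_j,a,p_j'\rangle$.
\end{itemize}
The \emph{balance} of a finite multiset of records is the formal sum of the messages sent, minus the sum of those received.

We claim that $x$ is accepted if and only if, for some $T\geq n$, the sum
\begin{equation}\label{eq:balance}
(T,\mathrm{accept},0,0)-(n,\mathrm{start},n,0)-\sum_{i=1}^n\langle1,i,x_i,i-1\rangle
\end{equation}
is a balance. The records of an accepting run have this balance. Conversely, suppose that some multiset does. Counting messages of the first kind at each time shows that there is exactly one record for each time in $(n,T]$, and no others, and that consecutive records agree. A message $\langle j,p,a,p'\rangle$ can then come only from a push at time $p$. By induction on time, the integers have their intended meaning and every pop removes the actual top symbol. So the records describe an accepting run.

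Fix a large integer $k$. An input for our procedure consists of an integer $\ell$, a power $s\leq2^\ell$ of $k$, and a signed sum $\Sigma$ of at most $s$ messages whose integers have $\ell$ bits. Write $\ell$ and $s$ in unary, and pad the input to length exactly $c's\ell^2$ for a suitable constant $c'$. Malformed inputs are rejected. If $s<ck$, guess at most $s^2$ records and compare their balance with $\Sigma$. Otherwise guess at most $ck^2$ sums $\Sigma_i$, each of at most $s/k$ messages, check that they add up to $\Sigma$, and make the calls $(\ell,s/k,\Sigma_i)$. By merge sort the check takes $O(s\ell^2)$ steps. This procedure has parameters $(ck^2,1/k)$, and $ck^{2-\beta}<1$ for large $k$. It accepts only balances.

Given an accepting run, form the graph whose vertices are the times $1,\dots,T+1$ and whose edges are the messages. It has degree at most 3. It is planar: place the times on a line, and draw the messages of one stack above the line and those of the other below. The balance of a set of steps is the signed sum of the edges leaving it. By Lemma~\ref{lem:partition} and induction on $s$, the procedure accepts the balance of every set of steps of order $s$, provided $T<2^\ell$.

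The reduction guesses $T$, $\ell$, and $s$, and outputs the padded sum \eqref{eq:balance}. The set of all steps has order $s$ once $s\geq\max\{\sqrt T,n+2\}$. So for an accepted input, $O(n^{\alpha/2}\log^2n)$ steps suffice.
\end{proof}

\begin{lemma}\label{lem:onetape}
Suppose that $L$ reduces in time $S(n)\geq n$ to the language of a divide and conquer procedure with $N\lambda^\beta<1$, where $\beta\geq2$. Then a one-tape machine accepts $L$ in time $O(S^\beta)$.
\end{lemma}
\begin{proof}
One tape simulates a multitape machine with quadratic overhead. After simulating the reduction, keep the pending calls in a list on the tape. Repeatedly replace the last entry $x$ by the calls of a run on $x$, working at the right end of the list, and accept when the list is empty. Each replacement takes $O(|x|^2+1)$ steps, and inputs of bounded length are decided from a table. The bound follows from Fact~\ref{fact:rec}.
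\end{proof}

\section{Proofs of the main theorems and closing remarks}\label{sec:closing}
\begin{thm}\label{thm:A}
A finitely generated group $G$ embeds in a prairie group if and only if its word problem can be solved by divide and conquer. In that case there is an undistorted embedding.
\end{thm}
\begin{proof}
Let $\Gamma$ be a prairie group. By Theorem~\ref{thm:lsp} there is an $N$ such that every sufficiently long null word $w$ has a diagram with at most $N$ regions, each of perimeter at most $3|w|/4$. The diagram has at most $(N+1)|w|$ edges. So $w$ is freely equal to a product $\prod u_iw_iu_i^{-1}$ of at most $N$ terms, where each $w_i$ is null, $|w_i|\leq3|w|/4$, and $|u_i|\leq(N+1)|w|$.

A procedure can guess the $u_i$ and $w_i$, check the free equality in linear time with a stack, and call itself on the $w_i$. Short words are decided from a table. Its language is the word problem of $\Gamma$. As noted after Definition~\ref{def:dc}, the property passes to finitely generated subgroups.

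Conversely, suppose that a procedure solves the word problem of $G$. Apply Theorem~\ref{thm:C} with the identity reduction, $S(n)=n$, and any $\beta\geq2$ for which $N\lambda^\beta<1$. Given $\lambda'\in(0,1)$ and a null word $w$ of $\Gamma$ of length $n\geq1$, take $r=\lceil\lambda'n/\kappa\rceil$. Then
\[\Area_{\lambda'n+\kappa}(w)\leq\kappa(\kappa^2/\lambda')^\beta,\]
and the right side does not depend on $w$. By Theorem~\ref{thm:lsp}, $\Gamma$ is a prairie group.
\end{proof}

\begin{thm}\label{thm:B}
For a finitely generated group $G$ and a real number $\alpha\geq2$, the following are equivalent.
\begin{enumerate}
\item For every $\epsilon>0$, the group $G$ embeds in a finitely presented group with Dehn function $\preceq n^{\alpha+\epsilon}$.
\item For every $\epsilon>0$, a one-tape machine accepts the word problem of $G$ in time $O(n^{\alpha+\epsilon})$.
\end{enumerate}
When these hold, the embeddings can be chosen undistorted.
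\end{thm}
\begin{proof}
Either condition implies that, for every $\epsilon>0$, a two-stack machine accepts the word problem in time $O(n^{\alpha+\epsilon})$. For (1) this is Lemma~\ref{lem:twostack}. Let $\alpha'>\alpha$ and $\beta>2$. By Proposition~\ref{prop:planar}, the word problem reduces in time $S(n)=n^{\alpha'/2}$ to the language of a procedure with $N\lambda^\beta<1$.

Theorem~\ref{thm:C}, with $r=1$, gives an undistorted embedding in a finitely presented group with Dehn function $\preceq n^{\alpha'\beta/2}$. Lemma~\ref{lem:onetape} gives a one-tape machine accepting in time $O(n^{\alpha'\beta/2})$. Since $\alpha'\beta/2$ can be taken arbitrarily close to $\alpha$, both conditions follow.
\end{proof}

\begin{corollary}\label{cor:examples}
The following are undistorted subgroups of prairie groups.
\begin{enumerate}
\item Finitely generated contracting self-similar groups.
\item The wreath products $\Z^d\wr G$, where $G$ is a finitely generated subgroup of a prairie group.
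\item Free solvable groups of finite rank.
\end{enumerate}
\end{corollary}
\begin{proof}
For (1), the usual algorithm \cite[Section~2.13]{Nek} is a divide and conquer procedure. Choose a finite symmetric generating set containing the nucleus, and a level of the tree at which all sections of products of at most two generators are generators. A word of length $n$ is null if and only if it fixes that level and all of its sections there are trivial. The sections are computed in linear time, as words of length at most $\lceil n/2\rceil$.

For (2), consider the following auxiliary problem. We are given words $e,u,v$ in $G$, with marks inserted in $u$ and $v$. We ask for a bijection from the marks of $u$ to those of $v$ such that the prefixes $u'$ and $v'$ at matched marks satisfy $u'=ev'$ in $G$. To solve it, cut $u$ and $v$ into ten nearly equal pieces each, and guess for every mark which piece contains its partner. If two pieces contain partners, then the displacement between their initial points is represented by a word no longer than the two pieces together. Guess that word, verify it using the procedure for $G$, and make a recursive call for these two pieces and the marks assigned to them. This is a divide and conquer procedure.

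A word in $\Z^d\wr G$ is null exactly when its image in $G$ is null and, for each generator of $\Z^d$, the positive and negative occurrences can be matched in this way with $e=1$. This proves (2). Item (3) follows by induction on the derived length, using the Magnus embedding of $F_d/[R,R]$ in $\Z^d\wr(F_d/R)$, and then Theorem~\ref{thm:A}.
\end{proof}

\begin{corollary}\label{cor:position}\hfill
\begin{enumerate}
\item Unless $\mathrm{NP}\subseteq\mathrm{DSPACE}(n)$, some finitely presented group with polynomial Dehn function embeds in no prairie group.
\item Suppose that, for some $\epsilon>0$, the true quantified Boolean formulas of length $\ell$ cannot be recognized in nondeterministic time $O(2^{\epsilon\ell})$. Then for every $\alpha$ there is a prairie group that embeds in no finitely presented group with Dehn function $\preceq n^\alpha$.
\end{enumerate}
\end{corollary}
\begin{proof}
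A depth-first search through the runs of a divide and conquer procedure uses space $O(\sum_j\lambda^jn)=O(n)$. Every language in NP reduces in deterministic linear time to the word problem of a finitely presented group with polynomial Dehn function \cite[Theorem~1.3]{SBR}. With Theorem~\ref{thm:A}, this proves (1).

For (2), assume that $\alpha\geq1$ and fix an integer $j$. Pad a formula of length $\ell$ to length $\ell\,2^{\lceil\ell/j\rceil}$. Eliminate the outer $j$ quantifiers, branching on the universal ones and guessing the existential ones. This produces at most $2^j$ formulas, which we pad to half of the input length. When no quantifiers remain, evaluate the formula. This is a divide and conquer procedure.

Apply Theorem~\ref{thm:C} to it, with $G$ trivial, $S(n)=n$, and a reduction that always outputs one fixed accepted string. We obtain a prairie group $\Gamma$. Suppose that $\Gamma$ embeds in a group with Dehn function $\preceq n^\alpha$. By Theorem~\ref{thm:C}\eqref{C:lang} and Lemma~\ref{lem:twostack}, true formulas are then recognized in nondeterministic time $O(\ell^\alpha2^{\alpha\ell/j})$. For $j>\alpha/\epsilon$ this contradicts the hypothesis.
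\end{proof}

Our methods leave the following questions open.
\begin{enumerate}
\item Does every prairie group embed in a strongly shortcut group?
\item Does every prairie group embed in a group all of whose asymptotic cones are contractible?
\item Can the $\epsilon$ in Theorem~\ref{thm:B} be removed, or replaced by a power of $\log n$?
\item Can one prove, with no hypothesis from complexity theory, that some group with word problem in NP embeds in no prairie group?
\end{enumerate}
Strongly shortcut groups are prairie groups. So by Theorem~\ref{thm:A}, a positive answer to the first question would characterize their finitely generated subgroups as well.

\end{document}
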